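\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}

\title[Kerr Black Holes with Proca Hair]{Existence of Kerr Black Holes \\ with Proca Hair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

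\begin{abstract}
For every rotating non-extreme Kerr black hole and every non-zero azimuthal number, we construct infinitely many families of stationary, asymptotically flat black holes with time-periodic vector hair, which solve the Einstein--Proca equations and bifurcate from the Kerr solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The purpose of this paper is to prove that a rotating black hole can carry a massive vector field in equilibrium. We consider a four-dimensional Lorentzian metric~$g$, a complex one-form~$A$ with~$F=dA$ and a mass~$\mu>0$, subject to the Einstein--Proca equations
\begin{equation} \label{EP}
R_{ij} - \tfrac12\, R\, g_{ij} = T_{ij}\:, \qquad \nabla^i F_{ij} = \mu^2 A_j \:,
\end{equation}
where
\[ T_{ij} = \re \big( \overline{F}_{il} F_j{}^l + \mu^2\, \overline{A}_i A_j \big)
- \tfrac12\, g_{ij} \big( \tfrac12\, \overline{F}_{lm} F^{lm} + \mu^2\, \overline{A}_l A^l \big) \:. \]
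The Kerr metric with~$A=0$ is a solution. Denoting the angular velocity of its horizon by~$\Omega$, we look for nearby solutions in which~$A$ is a single azimuthal mode rotating with the horizon,
\begin{equation} \label{ansatz}
\Lie_{\partial_\varphi} A = i k A \:, \qquad \Lie_{\partial_t} A = -i \omega A \:, \qquad \omega = k \Omega\:.
\end{equation}
The phase of~$A$ drops out of~$T_{ij}$, so that the metric can be stationary and axisymmetric. Our result is the following.

\begin{Thm} \label{thmmain}
Consider a Kerr black hole with~$M^2>a^2>0$, and let~$k \in \Z \setminus \{0\}$. There are masses~$\mu_1>\mu_2>\cdots$ with~$\mu_j \to |k\Omega|$ such that for every~$j$, the equations~\eqref{EP} have a one-parameter family of solutions~$(g_s, A_s, \mu(s))$, $0 \leq s<s_0$, which starts at the Kerr metric with~$A_0=0$ and~$\mu(0)=\mu_j$. For~$s>0$, the metric~$g_s$ describes a stationary, axisymmetric, asymptotically flat black hole with a non-degenerate bifurcate horizon, and~$A_s$ is a non-zero field of the form~\eqref{ansatz} which decays exponentially at infinity. Both~$g_s$ and~$A_s$ are real analytic across the horizon.
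\end{Thm}
\noindent
By scaling, $\mu$ can be held at any prescribed value (Corollary~\ref{corfixed}). Thus the no-hair property fails for the complex Proca field, and it fails for every ratio~$0<|a|/M<1$.

The question goes back to Bekenstein~\cite{bekenstein}, who excluded massive vector hair under the assumption that the field shares the symmetries of the metric. For a complex \emph{scalar} field this assumption is known to be essential. Linear bound states of the form~\eqref{ansatz}, called clouds, were found by Hod~\cite{hod} and constructed rigorously by Shlapentokh-Rothman~\cite{SR}. The corresponding hairy black holes were computed by Herdeiro and Radu~\cite{HR}, and their existence was proved by Chodosh and Shlapentokh-Rothman~\cite{CSR}. This last paper is the closest predecessor of the present one (see also~\cite{jabiri} for Vlasov matter). For the \emph{vector} field, hairy black holes were found numerically by Herdeiro, Radu and R\'unarsson~\cite{HRR}, and their fundamental branch in~\cite{SBCHR}. The linear problem has been studied by separation of variables and numerics~\cite{FKKS, dolan}. These black holes are of physical interest because, in the simulations of East and Pretorius~\cite{EPr}, the superradiant instability saturates in a state of the form~\eqref{ansatz}. This contrasts with the vacuum case, where non-linear stability of the whole non-extreme Kerr family has recently been obtained~\cite{hintz, szeftel}. To our knowledge, no existence proof for Kerr black holes with Proca hair has been given for any value of the parameters. One obstacle is that the quadratic form of the Proca field is strongly indefinite. A cloud is therefore not a minimizer, and there is no evident reason for it to be simple.

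Our method has parallels with the treatment of the Teukolsky equation by Finster and Smoller~\cite{FS}. They fix the azimuthal mode and replace the energy by a positive scalar product. Their operator then differs from a symmetric one only by a bounded term, however fast the black hole rotates, so that the resolvent exists for large values of the spectral parameter. Working with contour integrals and with finite-dimensional invariant subspaces, which may contain Jordan chains, they arrive at the question of whether the resolvent has poles. These are excluded with the help of Whiting's mode stability~\cite{whiting}.

We study the stationary problem, with~$\mu^2$ as the spectral parameter. On a fixed azimuthal mode, the Kerr connection is a bounded perturbation of the connection of a complete \emph{Riemannian} manifold (Lemma~\ref{lemmaconn}). This removes the ergosphere, the horizon and the axis from the analysis, and it gives the resolvent of the Proca operator (Lemma~\ref{lemmares}). The question about poles now has two opposite answers. The Proca resolvent has infinitely many real poles (Proposition~\ref{prpindex}), and a contour integral around such a pole gives an invariant subspace on which a Morse index jumps (Proposition~\ref{prpcontour}). The linearized Einstein operator, on the other hand, is invertible (Proposition~\ref{prpgrav}). Here the input is mode stability, in the form proved by Andersson, H\"afner and Whiting~\cite{AHW}. Finally, we fix the gauge in a way which keeps the equations variational. The non-linear problem then reduces to a gradient equation on the invariant subspace, where the jump of the index forces a bifurcation, whatever the multiplicity of the pole (Theorem~\ref{thmfinal}). Unlike in~\cite{FS}, no separation of variables and no ODE estimates are needed.

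Several ideas are taken from the literature. The use of imaginary time, with the horizon as the origin of polar coordinates, is due to Gibbons and Hawking~\cite{GH}. It has been combined with DeTurck's gauge fixing~\cite{deturck} in numerical work on rotating black holes~\cite{AKW}, and with the implicit function theorem for negative cosmological constant~\cite{CDK}. That a jump of the Morse index implies bifurcation is a known principle for variational problems~\cite{CL, FPR}.

\section{Preliminaries} \label{secprelim}
Let~$g_0$ be the Kerr metric of mass~$M$ and angular momentum~$aM$, with~$M^2>a^2>0$ and signature~$(-+++)$. In Boyer--Lindquist coordinates~$(t,r,\vartheta,\varphi)$ we set
\begin{gather*}
\Delta = r^2-2Mr+a^2 = (r-r_0)(r-r_1)\:, \qquad U = r^2+a^2\cos^2\vartheta\:, \\
\Sigma = (r^2+a^2)^2 - a^2 \Delta \sin^2 \vartheta \:,
\end{gather*}
where~$r_0<r_1$. The angular velocity and the surface gravity of the horizon~$r=r_1$ are
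\begin{equation} \label{Omkappa}
\Omega = \frac{a}{r_1^2+a^2} \:, \qquad \kappa = \frac{r_1-r_0}{2\,(r_1^2+a^2)} \:.
\end{equation}
With the corotating angle~$\psi = \varphi - \Omega t$, the metric in the exterior~$r>r_1$ has the orthonormal coframe
\[ \theta^0 = N\, dt\:, \quad \theta^1 = \sqrt{U/\Delta}\; dr\:, \quad \theta^2 = \sqrt{U}\, d\vartheta\:, \quad
\theta^3 = \sqrt{X}\, (d\psi + w\, dt) \:, \]
where
\[ N^2 = \frac{\Delta U}{\Sigma}\:, \qquad X = \frac{\Sigma \sin^2\vartheta}{U}\:, \qquad w = \Omega - \frac{2Mar}{\Sigma}\:. \]
The function~$w$ vanishes at~$r=r_1$. Hence~$w/(r-r_1)$ is an analytic function of~$r \geq r_1$ and~$\cos \vartheta$. At infinity,
\begin{equation} \label{asy}
N^{-2} = 1 + \frac{2M}{r} + O(r^{-2})\:, \qquad w = \Omega + O(r^{-3}) \:.
\end{equation}
Throughout, $O(r^\beta)$ refers to Cartesian components and includes the bound~$O(r^{\beta-j})$ for all derivatives of order~$j$. Unless another metric is indicated, $\nabla$, $\Box$, $\Div$ and the bilinear contraction~$\la .,. \ra$ refer to~$g_0$.

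The Killing fields
\[ K = \partial_t + \Omega\, \partial_\varphi \:, \qquad Z = \partial_\varphi \]
are the coordinate fields of~$t$ and~$\psi$ in the chart~$(t,r,\vartheta,\psi)$. We also use the isometries~$\sigma_1 : (t,\varphi) \mapsto (-t,-\varphi)$ and~$\sigma_2 : \vartheta \mapsto \pi - \vartheta$. We fix~$k \in \Z \setminus \{0\}$ and set~$\omega = k\Omega \neq 0$.

\begin{Def}
A covariant tensor field~$u$ in the exterior is an \emph{$l$-mode} if~$\Lie_K u=0$ and~$\Lie_Z u = ilu$. A real $0$-mode is \emph{admissible} if it is invariant under~$\sigma_1$ and~$\sigma_2$. An \emph{admissible potential} is a complex one-form~$A$ which is a $k$-mode and satisfies~$\sigma_1^* A = \overline{A}$ and~$\sigma_2^* A = A$.
\end{Def}
\noindent
The admissible potentials satisfy~\eqref{ansatz} and form a real vector space. Its complexification is obtained by dropping the condition involving~$\sigma_1$. If~$g$ is an admissible metric and~$A$ an admissible potential, then the Einstein tensor and~$T_{ij}$ are admissible, and~$\nabla^i F_{ij}$ is an admissible potential.

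We recall a standard fact on the flat Laplacian (see for example~\cite{bartnik}). Let~$v$ be defined outside a ball in~$\R^3$, and let~$\nu>0$, $\nu \neq 1$. Then
\begin{equation} \label{flat}
v = O(r^{1/2})\:,\;\; \Delta_{\R^3} v = O(r^{-2-\nu}) \quad \Longrightarrow \quad v = \text{const} + O \big(r^{-\min(\nu,1)} \big)\:.
\end{equation}

\section{Euclidean Formulation}
Let~$\sN = \R^2 \times S^2$. On~$S^2$ we use the coordinates~$(\vartheta, \psi)$, and on~$\R^2$ we write
\[ (y^1, y^2) = (\varrho \cos \kappa \tau, \,\varrho \sin \kappa\tau) \:, \qquad r = r_1 + \varrho^2 \:. \]
We endow~$\sN$ with the Riemannian metric
\[ \gamma = N^2\, d\tau^2 + \frac{U}{\Delta}\, dr^2 + U\, d\vartheta^2 + X\, d\psi^2 \:. \]
Using~\eqref{Omkappa}, it can be written as
\begin{align*}
\gamma &= \frac{4U}{r-r_0} \big( d\varrho^2 + \kappa^2 \varrho^2 d\tau^2 \big) + U \big( d\vartheta^2 + \sin^2 \vartheta\, d\psi^2 \big) \\
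&\quad + c_1\, (\varrho^2 d\tau)^2 + c_2\, (\sin^2 \vartheta\, d\psi)^2
\end{align*}
with analytic functions~$c_1, c_2$ of~$r$ and~$\cos\vartheta$. Therefore~$\gamma$ is real analytic on all of~$\sN$. It is complete and asymptotic to the flat metric on~$S^1 \times \R^3$. We denote its Levi-Civita connection by~$D$. The one-forms~$w\, d\tau$ and~$X d\psi$ are also analytic on~$\sN$.

To an $l$-mode~$u$ we associate a complex, $\tau$-independent tensor field~$u^E$ on~$\sN$. It is obtained by expanding~$u$ in the coframe~$\theta^a$ and substituting
\[ \theta^0 \to -iN\, d\tau\:, \qquad \theta^3 \to \sqrt{X}\, d\psi \:, \]
leaving~$\theta^1$, $\theta^2$ and the components unchanged. Then~$g_0^E = \gamma$, and the map~$u \mapsto u^E$ commutes with tensor products and contractions. Complex conjugation of~$u$ corresponds to conjugating~$u^E$ and reflecting~$\tau \to -\tau$. The next lemma shows that the rotation of the black hole enters only through bounded terms of order zero.

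\begin{Lemma} \label{lemmaconn}
There is an analytic bundle map~$\Gamma = O(r^{-3})$ on~$\sN$ such that for every $l$-mode~$u$,
\begin{equation} \label{conn}
(\nabla u)^E = D u^E + \Gamma\, u^E - l\, w\, d\tau \otimes u^E \:.
\end{equation}
\end{Lemma}
\begin{proof}
Each frame component~$v$ of~$u$ satisfies~$Kv=0$ and~$Zv=ilv$. Since~$d\psi = X^{-1/2}\theta^3 - w\,dt$, we get~$(dv)^E = dv - l w v\, d\tau$. This accounts for the last term. Moreover, $(d\theta^a)^E = d\big((\theta^a)^E\big)$ for~$a=0,1,2$, whereas
\[ (d\theta^3)^E = d\big((\theta^3)^E\big) - i \sqrt{X}\; d(w\, d\tau) \:. \]
By the Koszul formula, the connection coefficients depend linearly on the~$d\theta^a$. Hence~$\Gamma$ acts on each index by a fixed linear combination of permutations of the tensor~$d(w\,d\tau) \otimes X d\psi$. This tensor is analytic, and it is~$O(r^{-3})$ by~\eqref{asy}.
\end{proof}

Let~$\hat{u}$ be the tensor obtained from~$u$ by the substitution~$dt \to -i\,d\tau$ alone. Then
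\[ \hat{u} = u^E(J\,.\,, \ldots, J\,.\,) \qquad \text{with} \qquad J = 1 - i w\, d\tau \otimes Z \:, \]
and~$J$ is an analytic automorphism of the complexified tangent bundle. In particular, $\hat{g}_0$ is an analytic, non-degenerate complex metric. The curvature tensor of~$g_0$ therefore also corresponds to an analytic tensor on~$\sN$, which is~$O(r^{-3})$.

In order to describe the horizon, we use the Kruskal coordinates
\[ \mathsf{X} = \varrho \cosh \kappa t\:, \qquad \mathsf{T} = \varrho \sinh \kappa t \]
together with~$\vartheta$ and~$\psi$. In these coordinates~$K$ is a boost, the exterior is the wedge~$\mathsf{X}>|\mathsf{T}|$, and the bifurcation sphere is~$\mathsf{X}=\mathsf{T}=0$.

\begin{Lemma} \label{lemmaext}
If~$u^E$ is real analytic on~$\sN$, then~$u$ extends analytically to the region~$\mathsf{X}^2-\mathsf{T}^2>-\delta$ for some~$\delta>0$.
\end{Lemma}
\begin{proof}
The tensor~$\hat{u}$ extends holomorphically to~$(y^1,y^2)$ near~$0 \in \C^2$, and the extension is invariant under infinitesimal rotations. Its restriction to~$y^1=\mathsf{X}$, $y^2 = i \mathsf{T}$, which means~$\tau=it$, is thus boost invariant and agrees with~$u$ in the wedge. The flow of~$K$ spreads a neighborhood of the origin over a region~$|\mathsf{X}^2-\mathsf{T}^2|<\delta$. The remainder of the left wedge is reached by the rotation~$y \mapsto -y$.
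\end{proof}

From now on, regularity and norms of~$u$ are always those of~$u^E$ on~$(\sN, \gamma)$. Thus~$|u|$ is the Euclidean norm of the frame components, $\|.\|$ is the~$L^2$-norm, and~$H^n$ are the usual Sobolev spaces. The spaces~$\sH^n$ and~$\sH_*^n$ consist of admissible one-forms or symmetric two-tensors, and~$\sA^n$ of admissible potentials, with the norms
\begin{gather*}
\|u\|_{\sH^n} = \sum_{j \leq n} \|r^{j-1} D^j u\| \:, \qquad \|u\|_{\sH_*^n} = \sum_{j \leq n} \|r^{j+1} D^j u\|\:, \\
\|A\|_{\sA^n} = \|r^6 A\|_{H^n} \:.
\end{gather*}
Since all fields are independent of~$\tau$, near infinity these are standard weighted spaces on~$\R^3$. A field which lies in~$\sH^n$ for all~$n$ is~$O(r^{-1/2})$.

Besides the positive scalar product of~$L^2$, we need the indefinite pairing
\begin{equation} \label{pairing}
(u,v) = \int_\sN \la \overline{u}, v \ra\; dv_\gamma
\end{equation}
of two $l$-modes. It is real on admissible fields. The metrics~$g_0$ and~$\gamma$ have the same volume density. Hence for a one-form~$Y$ which is a $0$-mode, $\Div Y = \Div_\gamma Y^E$. As a consequence, we may integrate by parts in~\eqref{pairing} without boundary terms at the horizon.

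\section{Resolvent Estimates}
Since~$w/N$ is bounded, we can fix~$\varepsilon \in (0,1]$ with
\begin{equation} \label{epsdef}
\varepsilon\, k^2 \sup \frac{w^2}{N^2} \leq \frac{\omega^2}{2} \:.
\end{equation}
For a metric~$g$ we define the gauge-fixed Proca operator by
\[ (P_g A)_j = - \nabla^i F_{ij} - \varepsilon\, \nabla_j \nabla^i A_i \]
(with the connection of~$g$), and we set~$P=P_{g_0}$. The spectral parameter is~$z=\mu^2$. The term containing~$\varepsilon$ will be removed in Proposition~\ref{prpsolution}. By Lemma~\ref{lemmaconn}, $P$ acts on $k$-modes as the elliptic operator~$d^*d + \varepsilon\, dd^*$ of~$\gamma$ plus terms of lower order whose coefficients are bounded together with all derivatives. It is symmetric for the indefinite pairing~\eqref{pairing}. In this section we work with the complexified space of potentials.

We decompose~$A = \alpha + f \theta^0$, where~$\alpha$ is a combination of~$\theta^1, \theta^2, \theta^3$. Up to a factor, $\alpha^E$ and~$\beta := f N d\tau$ are the even and odd parts of~$A^E$ under~$\tau \to -\tau$. Therefore the decomposition is bounded in every Sobolev space. We identify~$\alpha$ with~$\alpha^E$ and introduce the bundle map
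\[ B \alpha = \frac{1}{N} \Big( i k w\, \alpha + \alpha(Z)\, dw \Big) \:. \]
It is bounded, because~$|dw|/N$ is bounded near~$\varrho=0$, and by~\eqref{asy},
\begin{equation} \label{Basy}
|B\alpha|^2 = \omega^2 \Big( 1 + \frac{2M}{r} + O(r^{-2}) \Big) |\alpha|^2 \:.
\end{equation}
We denote the supremum of its pointwise norm by~$b \geq |\omega|$.

\begin{Lemma} \label{lemmaform}
For real~$z$, the form~$q_z(A) := (A, (P+z)A)$ is given by
\begin{equation} \label{qform}
\begin{split}
q_z(A) = \int_\sN \bigg( &|d\alpha|^2 + \varepsilon\, \Big| \Div_\gamma \alpha + \frac{ikw}{N} f \Big|^2
+ z\, |\alpha|^2 \\
&- z\,|f|^2 - \Big| \frac{d(Nf)}{N} + B \alpha \Big|^2 \bigg)\, dv_\gamma \:.
\end{split}
\end{equation}
\end{Lemma}
\begin{proof}
Integration by parts gives the integrand~$\frac12 \la \overline{F}, F\ra + \varepsilon\, |\Div A|^2 + z \la \overline{A}, A \ra$. In coordinates, $A = \alpha^E + (w\, \alpha(Z) + Nf)\, dt$. Taking the exterior derivative and re-expanding in the coframe, we find that the spatial part of~$F$ is~$d\alpha$, and that the remaining part is
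\[ \big( w\, \iota_Z d\alpha + d(w\, \alpha(Z)) + d(Nf) \big) \wedge dt = \Big( B\alpha + \frac{d(Nf)}{N} \Big) \wedge \theta^0 \:. \]
Here we used Cartan's formula and~$\Lie_Z \alpha = ik\alpha$. The vector field dual to~$\theta^0$ is~$-(K-wZ)/N$. It is divergence-free and maps~$f$ to~$ikwf/N$. This gives the expression for~$\Div A$.
\end{proof}

Note that~$|d(Nf)|/N = |d\beta|$ and~$\Div_\gamma \beta=0$. Since~$\gamma$ has bounded curvature, the Weitzenb\"ock formula shows that~$\|d\zeta\|^2 + \|\Div_\gamma \zeta\|^2 + \|\zeta\|^2$ is equivalent to~$\|\zeta\|_{H^1}^2$ for one-forms~$\zeta$. Together with~\eqref{epsdef}, this gives for~$z \geq \omega^2$
\begin{align}
q_z(\alpha) &= \|d\alpha\|^2 + \varepsilon\, \|\Div_\gamma \alpha\|^2 + z\, \|\alpha\|^2 - \|B\alpha\|^2\:, \label{qplus} \\
-q_z(f\theta^0) &\geq \|d\beta\|^2 + \Big(z - \frac{\omega^2}{2} \Big) \|\beta\|^2 \;\geq\; c\, \|\beta\|_{H^1}^2 \label{qminus}
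\end{align}
with a constant~$c>0$.

\begin{Lemma} \label{lemmares}
For~$\re z > b^2$, the resolvent~$R_z = (P+z)^{-1}$ exists on~$L^2$, and
\[ \|R_z\| \leq \frac{1}{\re z - b^2} \:. \]
For~$\re z>\omega^2$, the operator~$P+z$ is Fredholm of index zero from~$H^1$ to~$H^{-1}$, from~$H^n$ to~$H^{n-2}$ and from~$\sA^n$ to~$\sA^{n-2}$ \textup{(}$n \geq 2$\textup{)}. The resolvent is meromorphic in this half plane, with principal parts of finite rank. Away from its poles, it maps~$\sA^{n-2}$ to~$\sA^n$.
\end{Lemma}
\begin{proof}
The positive scalar product of~$L^2$ is obtained from~\eqref{pairing} by flipping the sign of~$f$ in the first argument. Since~$P$ is symmetric for~\eqref{pairing}, the mixed terms then become purely imaginary. Thus, with~$x=\re z$,
\begin{equation} \label{garding}
\re\, \la A, (P+z) A \ra_{L^2} = q_x(\alpha) - q_x(f\theta^0) \:.
\end{equation}
If~$x>b^2$, the right side is coercive on~$H^1$ and at least~$(x-b^2)\|A\|^2$. The first claim follows from the Lax--Milgram theorem.

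Now let~$x>\omega^2$. By~\eqref{Basy}, the expression~\eqref{garding} becomes coercive if we add~$b^2 \chi(r)$ to~$P$, where~$\chi \geq 0$ is a cutoff function equal to one on a sufficiently large ball. This is a compact perturbation. Hence~$P+z$ is Fredholm of index zero from~$H^1$ to~$H^{-1}$ and, by elliptic regularity, from~$H^n$ to~$H^{n-2}$. Conjugation by~$r^6$ changes~$P$ by a first order operator with decaying coefficients, which is again compact. This gives the statement for~$\sA^n$. Meromorphy follows from the analytic Fredholm theorem. If~$z$ is not a pole, then~$P+z$ is injective on~$\sA^n$ and thus invertible.
\end{proof}

\section{Existence of Poles on the Real Axis}
Let~$\sV$ be the real Hilbert space of admissible potentials in~$H^1$, and let~$\sV = \sV_+ \oplus \sV_-$ be its splitting into the forms~$\alpha$ and~$f\theta^0$. By~\eqref{qminus}, $q_z$ is negative definite on~$\sV_-$. Hence for~$z \geq \omega^2$ we can define a quadratic form on~$\sV_+$ by
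\[ \tilde{q}_z(\alpha) = \max_{f \theta^0 \in \sV_-} q_z(\alpha + f\theta^0) \:. \]
The maximizer~$f_z(\alpha)$ is linear and bounded in~$\alpha$ and continuous in~$z$. The substitution~$f \mapsto f + f_z(\alpha)$ transforms
\begin{equation} \label{schur}
q_z \qquad \text{into} \qquad \tilde{q}_z \,\oplus\, q_z|_{\sV_-} \:.
\end{equation}
Let~$n(z)$ be the Morse index of~$\tilde{q}_z$, that is, the supremum of the dimensions of subspaces on which it is negative definite.

\begin{Prp} \label{prpindex}
The index~$n(z)$ is finite for~$z>\omega^2$, and it is locally constant away from the poles of~$R_z$. There is a sequence of real poles~$z_1>z_2>\cdots$ with~$z_j \to \omega^2$ such that~$n(z)$ takes different values on the two sides of each~$z_j$.
\end{Prp}
\begin{proof}
We have~$\tilde{q}_z \geq q_z|_{\sV_+}$. As in the previous proof, it follows that~$\tilde{q}_z$ is the sum of a coercive and a compact form if~$z>\omega^2$, and that it is coercive if~$z>b^2$. So~$n(z)$ is finite, and it vanishes for~$z>b^2$. By~\eqref{schur}, $\tilde{q}_z$ is degenerate only if~$P+z$ has a kernel. Hence~$n(z)$ can change only at the poles, which are isolated. It remains to show that~$n(z) \to \infty$ as~$z \searrow \omega^2$.

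We use the long range of the term~$2M/r$ in~\eqref{Basy}. Given~$m$, let~$\chi$ range over the unit sphere of an $m$-dimensional space of real functions in~$C_0^\infty((1,2))$. For large~$L$ set
\[ \alpha_L = L^{-|k|-\frac12}\; \chi(r/L)\; d \big( r^{|k|} \sin^{|k|}\vartheta\; e^{ik\psi} \big) \in \sV_+ \:. \]
Then~$\|\alpha_L\|$ is bounded from above and below, and~$\|D\alpha_L\| \leq C/L$. From~\eqref{qplus} and~\eqref{Basy},
\[ q_{\omega^2}(\alpha_L) \leq -\frac{c}{L} + \frac{C}{L^2} \qquad \text{with } c>0\:. \]
Next consider the terms in~\eqref{qform} which are linear in~$f$. After moving the derivative in~$d(Nf)$ to the other factor, they are bounded by
\[ C\, \|f\|\, \big( \|D\alpha_L\| + \|r^{-2}\alpha_L\| \big) \leq \frac{C}{L}\, \|f\| \:. \]
In view of~\eqref{qminus}, maximizing over~$f$ therefore adds at most~$C/L^2$. We conclude that for large~$L$, the form~$\tilde{q}_{\omega^2}$ is negative definite on an $m$-dimensional space. By continuity, $n(z) \geq m$ for~$z$ close to~$\omega^2$.
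\end{proof}

\section{Contour Integrals and Invariant Subspaces}
We fix one of the poles~$z_* = z_j$ of Proposition~\ref{prpindex} and define
\[ Q = \frac{1}{2\pi i} \oint_{|z-z_*|=\delta} R_z\; dz \:, \]
where~$\delta$ is so small that the closed disk contains no other pole. This is a projection of finite rank which commutes with~$P$ (see~\cite[Section~III.6]{kato}). Since the contour is symmetric about the real axis, $Q$ preserves the admissible potentials and is symmetric for the pairing~\eqref{pairing}. We denote its range in the admissible potentials by~$E$. The operator~$P$ is not self-adjoint on~$L^2$, and we do not exclude Jordan chains. Thus we only know that
\begin{equation} \label{nil}
(P+z)|_E = (z-z_*) + \text{(nilpotent)} \:.
\end{equation}

\begin{Prp} \label{prpcontour}
The space~$E$ lies in~$\sA^n$ for all~$n$, and the pairing~\eqref{pairing} is non-degenerate on~$E$. Moreover:
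\begin{itemize}
\item[(i)] The map~$P+z_* : \sA^6 \cap \ker Q \to \sA^4 \cap \ker Q$ is an isomorphism.
\item[(ii)] For real~$z \neq z_*$ the form~$q_z|_E$ is non-degenerate, and its Morse index for~$z<z_*$ differs from that for~$z>z_*$.
\end{itemize}
\end{Prp}
\begin{proof}
By Lemma~\ref{lemmares}, $Q$ maps~$\sA^n$ to itself. As~$\sA^n$ is dense in~$L^2$ and~$E$ is finite-dimensional, we get~$E = Q \sA^n \subset \sA^n$. The spaces~$E$ and~$\ker Q$ are complementary and orthogonal for~\eqref{pairing}, so the pairing is non-degenerate on each of them. The map in~(i) is injective and has index zero.

The first part of~(ii) follows from~\eqref{nil}. For the second part we use the spectral flow of the path~$z \mapsto q_z$, $z_*-\delta \leq z \leq z_*+\delta$, on~$\sV$. Recall that the spectral flow is an integer defined for continuous paths of Fredholm quadratic forms with non-degenerate end points (see~\cite{FPR}). It is invariant under continuous families of invertible substitutions and additive under direct sums. It vanishes on paths of non-degenerate forms. For forms which are coercive up to a compact form, it is the Morse index at the initial point minus that at the end point.

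We compute it in two ways. By~\eqref{schur} and~\eqref{qminus}, it equals~$n(z_*-\delta) - n(z_*+\delta)$, which is not zero. On the other hand, $q_z$ is the direct sum of its restrictions to~$E$ and to~$\sV \cap \ker Q$, and the latter is non-degenerate along the whole path. Hence the spectral flow also equals the jump of the Morse index of~$q_z|_E$.
\end{proof}

\section{Ruling out Gravitational Zero Modes}
For a symmetric two-tensor~$h$ we set
\[ (Lh)_{ij} = \Box h_{ij} + 2 R_{iljm}\, h^{lm}\:, \qquad (Ch)_j = \nabla^i h_{ij} - \tfrac12\, \nabla_j \tr h \:. \]
Since~$g_0$ is Ricci-flat, the linearized Ricci tensor is~$-\frac12 (Lh)_{ij} + \nabla_{(i} (Ch)_{j)}$, and
\begin{equation} \label{comm}
C L h = \Box\, Ch\:, \qquad C (\Lie_V g_0) = \Box V \:.
\end{equation}
The goal of this section is to invert~$L$ on admissible tensors.

\begin{Lemma} \label{lemmafred}
For~$n \geq 2$, the operators~$\Box$ on one-forms and~$L$ on symmetric two-tensors are Fredholm of index zero from~$\sH^n$ to~$\sH_*^{n-2}$. The elements of their kernels are real analytic on~$\sN$ and lie in~$\sH^n$ for all~$n$.
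\end{Lemma}
\begin{proof}
The Hardy inequality near infinity, the Poincar\'e inequality on a compact set and Kato's inequality give~$\|u/r\| \leq C\, \|Du\|$ for compactly supported~$u$. By the Lax--Milgram theorem and elliptic estimates rescaled to dyadic shells in~$\R^3$, the operator~$D^*D : \sH^n \to \sH_*^{n-2}$ is therefore an isomorphism. By Lemma~\ref{lemmaconn} with~$l=0$, both operators differ from~$-D^*D$ by a first order operator with analytic coefficients which are~$O(r^{-3})$. Such an operator is compact from~$\sH^n$ to~$\sH_*^{n-2}$. The last statement is elliptic regularity.
\end{proof}

\subsection{The Equation for One-Forms}
\begin{Lemma} \label{lemmavector}
Let~$V = O(r^{1/2})$ be an admissible one-form which is smooth on~$\sN$ and satisfies~$\Box V=0$. Then~$V=0$. In particular, $\Box : \sH^n \to \sH_*^{n-2}$ is an isomorphism on one-forms.
\end{Lemma}
\begin{proof}
If~$V=O(r^\beta)$, then the Cartesian components of~$V$ satisfy~$\Delta_{\R^3} V_j = O(r^{\beta-3})$. By~\eqref{flat}, $V$ is a constant form up to~$O(r^{-1/2})$. No non-zero constant one-form is invariant under~$Z$, $\sigma_1$ and~$\sigma_2$. Thus~$V=O(r^{-1/2})$, and a second application of~\eqref{flat} gives~$V=O(r^{-1})$. We may therefore integrate by parts to obtain
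\[ 0 = -(V, \Box V) = \int_\sN \Big( \tfrac12 \la dV, dV \ra + (\Div V)^2 \Big)\, dv_\gamma \:. \]
By $\sigma_1$-invariance, $V$ is a combination of~$\theta^1$ and~$\theta^2$, and~$dV$ is a multiple of~$\theta^1 \wedge \theta^2$. Hence both terms are non-negative, and they vanish. Since~$\sN$ is simply connected, $V=dv$ for a harmonic function~$v$ on~$(\sN,\gamma)$ which is independent of~$\tau$ and~$\psi$ and is~$O(r^{1/2})$. By~\eqref{flat}, $v$ has a limit at infinity, and the maximum principle shows that it is constant.
\end{proof}

\subsection{The Linearized Einstein Equations}
We use the case of zero frequency of the mode stability theorem of Andersson, H\"afner and Whiting~\cite{AHW}. For axisymmetric perturbations, this case goes back to Carter~\cite{carter}.

\begin{Thm}[\cite{AHW}] \label{thmAHW}
Let~$h$ be a smooth stationary solution of the linearized vacuum equations on a non-extreme Kerr spacetime, defined in the exterior and across the future horizon, with~$r^{j-1} \partial^j h \in L^2$ near infinity for all~$j$. Then
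\[ h = \dot{g} + \Lie_V g_0 \:. \]
Here~$\dot{g}$ is the derivative of the Kerr family, written in coordinates regular at the future horizon, in some direction of the mass and the angular momentum vector. The vector field~$V$ is stationary, smooth across the future horizon, and satisfies~$r^{j-2}\partial^j V \in L^2$ near infinity for all~$j$.
\end{Thm}

Variations of the Kerr parameters do not lie in our function space, because regularity on~$\sN$ fixes both~$\Omega$ and~$\kappa$. This is the reason for the following result.

\begin{Prp} \label{prpgrav}
The operator~$L : \sH^6 \to \sH_*^4$ is an isomorphism.
\end{Prp}
\begin{proof}
By Lemma~\ref{lemmafred} it suffices to prove injectivity. Let~$Lh=0$. Then~$Ch=0$ by~\eqref{comm} and Lemma~\ref{lemmavector}, so that~$h$ solves the linearized vacuum equations. By Lemma~\ref{lemmaext}, it extends across the bifurcate horizon as an analytic solution. We apply Theorem~\ref{thmAHW} and average over the flow of~$Z$. Then~$V$ commutes with~$K$ and~$Z$, and~$\dot{g}$ corresponds to a variation~$(\dot{M}, \dot{a})$ with fixed axis.

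We first show that~$\dot{M}=\dot{a}=0$. For a metric~$g$ with Killing fields~$K$ and~$Z$, consider the functions
\[ f_1 = g(K,K)\:, \qquad f_2 = g(K,Z)\:, \qquad f_3 = \tfrac12\, \nabla_i K^j\, \nabla_j K^i \:. \]
On the bifurcation sphere~$K$ vanishes, so that their values there do not depend on~$g$. Hence their variations in the direction~$h$ vanish on this sphere. Being invariant under~$K$, the variations vanish on the whole future horizon.

Near the future horizon, let~$g^s$ be the Kerr metric with parameters~$(M+s\dot{M}, a+s\dot{a})$, pulled back by the flow of~$V$ at time~$s$. Its derivative at~$s=0$ is~$h$. Its horizon is generated by~$K + (\Omega^s-\Omega) Z$, which is null and orthogonal to~$Z$ there. On the horizon of~$g^s$ we thus have
\[ f_1 = (\Omega^s-\Omega)^2\, g^s(Z,Z)\:, \qquad f_2 = -(\Omega^s-\Omega)\, g^s(Z,Z) \:. \]
We differentiate at~$s=0$. Since~$df_1 \neq 0$ on the future horizon, the first identity shows that the horizon is not displaced to first order. The second identity then gives~$\dot{\Omega}=0$. Consequently~$f_3 = (\kappa^s)^2 + O(s^2)$ on the horizon of~$g^s$, and~$\dot{\kappa}=0$. Now~$\Omega/\kappa = a/\sqrt{M^2-a^2}$ is a function of~$a/M$ with non-zero derivative, and for fixed~$a/M$ the surface gravity is proportional to~$1/M$. Hence~$\dot{M}=\dot{a}=0$.

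We have shown that~$h = \Lie_V g_0$ and that~$V$ is tangent to the horizon. In the exterior we may symmetrize~$V$ under~$\sigma_1$ and~$\sigma_2$ without changing~$h$. Symmetrizing under~$\sigma_1$ leaves only the part~$V^r \partial_r + V^\vartheta \partial_\vartheta$. The components~$V^r$ and~$V^\vartheta$ are the same in Boyer--Lindquist and in ingoing coordinates. They are therefore smooth up to~$r=r_1$, where~$V^r$ vanishes. Since~$(r-r_1)\,\partial_r = \frac12 \varrho\, \partial_\varrho$, the symmetrized field is smooth on~$\sN$. It is~$O(r^{1/2})$, and by~\eqref{comm} it satisfies~$\Box V = Ch = 0$. Lemma~\ref{lemmavector} gives~$V=0$ and thus~$h=0$.
\end{proof}

\section{The Non-Linear Equations}
We write~$g=g_0+h$ and denote the ratio of the volume forms of~$g$ and~$g_0$ by~$\rho$. We fix the gauge by adding terms to the Lagrangian, which we choose as
\begin{equation} \label{lagr}
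\rho\, \Big( -R_g + \tfrac12 \la \overline{F}, F \ra_g + z\, \la \overline{A}, A\ra_g + \varepsilon\, |\Div_g A|^2 \Big)
+ \tfrac12\, \la Ch, Ch \ra \:.
\end{equation}
Its Euler--Lagrange expressions with respect to~$h$ and~$A$ are
\begin{align*}
\sE_1^{ij} &= \rho\, \big( G^{ij} - T^{ij} - \tilde{T}^{ij} \big) - (\sD\, Ch)^{ij} \:, \\
\sE_2^j &= 2 \rho\; g^{jl}\, (P_g A + z A)_l \:.
\end{align*}
Here~$G$ is the Einstein tensor of~$g$, the tensor~$T$ is formed with~$\mu^2=z$, and the indices of~$G$, $T$ and~$\tilde{T}$ are raised with~$g$. Every term of~$\tilde{T}$ is quadratic in~$A$ and contains~$\Div_g A$ or its gradient as a factor. Finally,
\[ (\sD V)^{ij} = \nabla^{(i} V^{j)} - \tfrac12\, g_0^{ij}\, \Div V \:, \qquad \text{so that} \qquad \Div \sD V = \tfrac12\, \Box V \:. \]
We lower the indices of~$\sE_1$ and~$\sE_2$ with~$g_0$ and write~$u=(h,A)$ and~$\sE=(\sE_1, \sE_2)$.

\begin{Lemma} \label{lemmanonlin}
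For~$u$ near zero, $\sE$ is a real analytic map
\[ \sH^6 \times \sA^6 \times \R \;\longrightarrow\; \sH_*^4 \times \sA^4 \]
with~$\sE(0,z)=0$. Its derivative~$\sE'(u,z)$ with respect to~$u$ is symmetric for the pairing~\eqref{pairing}, and
\begin{equation} \label{lin}
\sE'(0,z)\,(h,A) = \Big( -\tfrac12 \big( Lh - \tfrac12\, g_0 \tr Lh \big),\; 2\,(P+z) A \Big) \:.
\end{equation}
\end{Lemma}
\begin{proof}
We express~$\sE$ through~$\nabla$ and the curvature of~$g_0$, and apply Lemma~\ref{lemmaconn} with~$l=0$ for~$h$ and~$l = \pm k$ for~$A$ and~$\overline{A}$. Then~$\sE$ becomes a polynomial in the derivatives of~$h$, $A$ and~$\overline{A}$ up to second order, whose coefficients are smooth on~$\sN$ and analytic in~$h$. The terms of~$\sE_1$ without~$A$ are of the form~$\nabla^2 h$, $\nabla h\, \nabla h$ or curvature times~$h$, multiplied by analytic functions of~$h$. They lie in~$\sH_*^4$ by the Sobolev product estimates, applied on a compact set and on rescaled dyadic shells. Since~$H^4$ is an algebra in dimension four, the terms containing~$A$ lie in~$r^{-12} H^4$, whose norm dominates that of~$\sH_*^4$. Likewise, $\sE_2 \in \sA^4$. All these products are bounded multilinear maps, which gives analyticity.

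Let~$v$ and~$v'$ be smooth admissible variations with compact support in~$\sN$. Then~$(v, \sE'(u,z)\, v')$ is the mixed second derivative, in the directions~$v$ and~$v'$, of the integral of~\eqref{lagr} over a compact subset of~$\sN$. Hence it is symmetric in~$v$ and~$v'$. The general case follows by density, because the pairing is continuous on~$\sH^6 \times \sH_*^4$ and on~$\sA^6 \times \sA^4$. Formula~\eqref{lin} follows from the expression for the linearized Ricci tensor.
\end{proof}

\begin{Prp} \label{prpsolution}
Suppose that~$\sE(u,z)=0$, where~$u$ is sufficiently small and~$z$ is close to~$z_*$. Then~$g$ and~$A$ solve the Einstein--Proca equations with~$\mu^2=z$. They are real analytic on~$\sN$. Moreover, $h=O(r^{-1})$, and~$A$ decays exponentially together with all its derivatives.
\end{Prp}
\begin{proof}
We first remove the gauge terms. Taking the divergence of the equation~$P_g A + zA=0$, we find that the $k$-mode~$\phi=\Div_g A$ satisfies~$(-\varepsilon\, \Box_g + z)\,\phi=0$. Hence
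\[ \int_\sN \big( \varepsilon\, \la d\overline{\phi}, d\phi \ra_g + z\, |\phi|^2 \big)\, \rho\; dv_\gamma = 0 \:. \]
For~$g=g_0$ the integrand equals~$\varepsilon |D\phi|^2 + (z - \varepsilon k^2 w^2/N^2)\, |\phi|^2$, which is positive definite by~\eqref{epsdef}. Passing to~$g$ changes it by at most~$C \sup |h|\, (|D\phi|^2 + |\phi|^2)$. Therefore~$\phi=0$. Thus~$A$ solves the Proca equation, $\tilde{T}$ vanishes, and~$T$ is divergence-free for~$g$.

Now the equation~$\sE_1=0$ and the Bianchi identity show that~$V = Ch \in \sH^5$ satisfies
\[ \Div_g \big( \rho^{-1}\, \sD V \big) = 0 \:. \]
As an operator from~$\sH^5$ to~$\sH_*^3$ acting on~$V$, the left side is close in norm to~$\frac12 \Box$. By Lemma~\ref{lemmavector} it is injective. Hence~$Ch=0$ and~$G=T$.

For the regularity, we regard~$h^E$, $A^E$ and~$(\overline{A})^E$ as independent unknowns on~$\sN$. They are of class~$C^3$ and solve an analytic second order system. This system is elliptic, because~\eqref{lin} is elliptic and~$u$ is small. By Morrey's theorem~\cite{morrey}, the solution is analytic.

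It remains to prove the decay. Outside a large ball, $P_g+z$ is an arbitrarily small perturbation of~$P+z$. By~\eqref{garding} it is coercive there. For small~$\eta>0$ it stays coercive after conjugation by~$e^{\eta \min(r,\ell)}$, uniformly in~$\ell$. Applying this to~$A$ times a cutoff function and letting~$\ell \to \infty$, we obtain~$e^{\eta r} A \in H^1$. We now use elliptic estimates alternately for~$A$, on balls of unit size, and for~$h$, on dyadic shells. This gives~$e^{\eta r} A \in H^n$ and~$h \in \sH^n$ for all~$n$, so that~$h=O(r^{-1/2})$. Finally, if~$h=O(r^{-\nu})$ with~$\nu \leq 1$, then the equation~$\sE_1=0$ shows that its Cartesian components satisfy~$\Delta_{\R^3} h = O(r^{-2-2\nu})$. Using~\eqref{flat} twice, we get first~$h=O(r^{-3/4})$ and then~$h=O(r^{-1})$.
\end{proof}

\section{Reduction to the Invariant Subspace and Proof of Existence}
By~\eqref{lin}, Proposition~\ref{prpgrav} and Proposition~\ref{prpcontour}~(i), we can apply the analytic implicit function theorem to the equations
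\begin{equation} \label{LS}
QA = \xi\:, \qquad \sE_1(u,z)=0\:, \qquad (1-Q)\, \sE_2(u,z) = 0 \:.
\end{equation}
For~$(\xi,z) \in E \times \R$ near~$(0,z_*)$, they have a unique small solution~$u(\xi,z)$, which depends analytically on~$\xi$ and~$z$. Since~$Q$ commutes with~$P$, we have
\begin{equation} \label{uexp}
u(\xi,z) = (0, \xi) + O(|\xi|^2) \:.
\end{equation}
The remaining equation~$Q \sE_2=0$ turns out to be a gradient equation.

\begin{Lemma} \label{lemmagrad}
There is an analytic function~$\Phi(\xi,z)$ such that~$\sE(u(\xi,z),z)=0$ if and only if~$d_\xi \Phi(\xi,z)=0$. The origin is a critical point of~$\Phi(.,z)$, with Hessian~$2 q_z|_E$.
\end{Lemma}
\begin{proof}
For fixed~$z$, define a one-form~$\Lambda$ on~$E$ by
\[ \Lambda_\xi(\zeta) = \big( \zeta,\, \sE_2(u(\xi,z),z) \big) \:, \qquad \zeta \in E\:. \]
By~\eqref{LS}, $\sE$ takes values in~$\{0\} \times E$. Since the pairing is non-degenerate on~$E$, the form~$\Lambda_\xi$ vanishes precisely when~$\sE$ does. For~$\zeta, \zeta' \in E$, the vector~$\sE' \partial_{\zeta'} u$ lies in~$\{0\} \times E$, whereas~$\partial_\zeta u - (0,\zeta)$ lies in~$\sH^6 \times \ker Q$. These two spaces are orthogonal. Therefore
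\[ \partial_{\zeta'} \Lambda(\zeta) = \big( \partial_\zeta u,\; \sE'\, \partial_{\zeta'} u \big) \:, \]
and this is symmetric in~$\zeta$ and~$\zeta'$ by Lemma~\ref{lemmanonlin}. Hence~$\Lambda$ is closed, and we set~$\Phi(\xi,z) = \int_0^1 \Lambda_{s\xi}(\xi)\, ds$. The Hessian is read off from~\eqref{uexp} and~\eqref{lin}.
\end{proof}

We can now prove the following more detailed version of Theorem~\ref{thmmain}.

\begin{Thm} \label{thmfinal}
Let~$\mu_j = \sqrt{z_j}$ with~$z_j$ as in Proposition~\ref{prpindex}. For every~$j$ there is a real analytic curve
\[ s \mapsto \big( h_s, A_s, \mu(s) \big) \in \sH^6 \times \sA^6 \times \R\:, \qquad 0 \leq s<s_0\:, \]
starting at~$(0,0,\mu_j)$, such that~$g_s=g_0+h_s$ and~$A_s$ solve~\eqref{EP} with mass~$\mu(s)$. For~$s>0$ the solutions have the following properties:
\begin{itemize}
\item[(i)] The metric is stationary and axisymmetric, and~$g_s-g_0=O(r^{-1})$. The potential satisfies~\eqref{ansatz} and decays exponentially.
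\item[(ii)] Both extend analytically across a bifurcate Killing horizon at~$r=r_1$ with surface gravity~$\kappa$ and angular velocity~$\Omega$. The future part of this horizon is the event horizon.
\item[(iii)] There are an integer~$p \geq 1$ and a solution~$A_* \neq 0$ of the Proca equation of mass~$\mu_j$ in the Kerr geometry such that
\[ A_s = s^p A_* + O(s^{p+1})\:, \qquad h_s = O(s^{2p}) \qquad \text{as } s \to 0\:. \]
In particular, $A_s \neq 0$, and~$g_s$ is not Ricci-flat.
\end{itemize}
\end{Thm}
\begin{proof}
Let~$z_*=z_j$. We claim that~$(0,z_*)$ is an accumulation point of the set
\[ S = \{ (\xi,z) \;|\; d_\xi \Phi(\xi,z)=0,\; \xi \neq 0 \} \:. \]
Otherwise there are a closed ball around the origin of~$E$ and an interval~$|z-z_*| \leq \delta$ such that, for all these~$z$, the origin is the only critical point of~$\Phi(.,z)$ in the ball. A complete orbit of the negative gradient flow which stays in the ball must then be the origin itself. Thus the ball is an isolating neighborhood for all these flows, and the Conley index of the origin is independent of~$z$ (see~\cite{conley}). At a non-degenerate critical point, this index is the homotopy type of the sphere whose dimension is the Morse index. This contradicts Lemma~\ref{lemmagrad} and Proposition~\ref{prpcontour}~(ii), proving the claim.

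The set~$S$ is semi-analytic. By the curve selection lemma~\cite{loj}, there is an analytic curve~$(\xi(s), z(s))$ which starts at~$(0,z_*)$ and lies in~$S$ for~$s>0$. We set~$(h_s,A_s) = u(\xi(s),z(s))$ and~$\mu(s)=\sqrt{z(s)}$. After decreasing~$s_0$, Proposition~\ref{prpsolution} applies. It shows that we have solutions of~\eqref{EP} and gives~(i).

The extension in~(ii) is provided by Lemma~\ref{lemmaext}. The field~$K=\partial_t + \Omega\, \partial_\varphi$ is Killing for~$g_s$ and acts as a boost with rate~$\kappa$ which fixes the sphere~$\mathsf{X}=\mathsf{T}=0$. Hence~$\mathsf{X} = \pm \mathsf{T}$ is a bifurcate Killing horizon with the stated constants. Since~$|h_s|$ is uniformly small, the light cones of~$g_s$ in the frame~$\theta^a$ are uniformly close to those of~$g_0$. Therefore every exterior point is joined to infinity by future and past directed timelike curves. Moreover, the null hypersurface~$\mathsf{X}=\mathsf{T}$ can be crossed by future directed curves only inwards. So its part~$\mathsf{T}>0$ is the event horizon.

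For~(iii), write~$\xi(s) = s^p A_* + O(s^{p+1})$ with~$A_* \neq 0$. The expansions follow from~\eqref{uexp}. The term of order~$s^p$ in the equation~$\sE_2=0$ gives~$(P+z_*)A_*=0$, and~$\Div A_*=0$ as in Proposition~\ref{prpsolution}. Finally, the energy density of a Proca field is positive wherever~$A \neq 0$. Hence the Einstein tensor of~$g_s$ does not vanish.
\end{proof}

\begin{Corollary} \label{corfixed}
Let~$\mu>0$, $k \in \Z \setminus \{0\}$ and~$0<|\chi|<1$ be given. There are infinitely many Kerr black holes with~$a/M=\chi$ from which a family of black holes with Proca hair of azimuthal number~$k$ bifurcates, all solving~\eqref{EP} with this fixed value of~$\mu$. Each member close to the bifurcation point has the same total mass and angular momentum as a non-extreme Kerr black hole, but is not isometric to it.
\end{Corollary}
\begin{proof}
The equations~\eqref{EP} are invariant under~$(g,A,\mu) \mapsto (\lambda^2 g, \lambda A, \mu/\lambda)$. We apply Theorem~\ref{thmfinal} with~$M=1$ and~$a=\chi$, and rescale with~$\lambda = \mu(s)/\mu$. The $j$-th family then bifurcates from the Kerr black hole of mass~$\mu_j/\mu$. By Stokes' theorem, the Komar mass and angular momentum at infinity are the sums of integrals over the bifurcation sphere and volume integrals of the matter terms. They are thus continuous in~$s$ and remain in the non-extreme range for small~$s$.
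\end{proof}

\section{Concluding Remarks}
The argument uses little about the matter model. What is needed is a Lagrangian which is invariant under a change of phase, and a linearized field equation whose index jumps. For a complex scalar field, \eqref{qform} is replaced by the simpler form
\[ \int_\sN \Big( |D\phi|^2 + \Big( z - \frac{k^2 w^2}{N^2} \Big) |\phi|^2 \Big)\, dv_\gamma \:, \]
and the same steps give another approach to the black holes of~\cite{CSR}.

Our result has several limitations. The construction is local, so that the hair is small. We do not follow the branches to the horizonless Proca stars to which they are connected numerically~\cite{HRR, SBCHR}. We do not determine the multiplicity of the poles~$z_j$, and accordingly we make no claim on the number of branches emanating from a given pole. The extreme case is not covered, because the manifold~$\sN$ is defined only for~$\kappa>0$. Finally, we say nothing about the stability of the new black holes. Deciding whether they arise dynamically from the superradiant instability, as the simulations in~\cite{EPr} suggest, remains an open problem.

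\begin{thebibliography}{99}

\bibitem{AKW} A.~Adam, S.~Kitchen, and T.~Wiseman, \emph{A numerical approach to finding general stationary vacuum black holes}, Class. Quantum Grav. \textbf{29} (2012), 165002.

\bibitem{AHW} L.~Andersson, D.~H\"afner, and B.F.~Whiting, \emph{Mode analysis for the linearized Einstein equations on the Kerr metric: the large $a$ case}, J. Eur. Math. Soc. \textbf{28} (2026), 3919--3981.

\bibitem{bartnik} R.~Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986), 661--693.

\bibitem{bekenstein} J.D.~Bekenstein, \emph{Nonexistence of baryon number for black holes. II}, Phys. Rev. D \textbf{5} (1972), 2403--2412.

\bibitem{carter} B.~Carter, \emph{Axisymmetric black hole has only two degrees of freedom}, Phys. Rev. Lett. \textbf{26} (1971), 331--333.

\bibitem{CSR} O.~Chodosh and Y.~Shlapentokh-Rothman, \emph{Time-periodic Einstein--Klein--Gordon bifurcations of Kerr}, Commun. Math. Phys. \textbf{356} (2017), 1155--1250.

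\bibitem{CL} S.-N.~Chow and R.~Lauterbach, \emph{A bifurcation theorem for critical points of variational problems}, Nonlinear Anal. \textbf{12} (1988), 51--61.

\bibitem{CDK} P.T.~Chru\'sciel, E.~Delay, and P.~Klinger, \emph{Non-singular spacetimes with a negative cosmological constant: IV. Stationary black hole solutions with matter fields}, Class. Quantum Grav. \textbf{35} (2018), 035007.

\bibitem{conley} C.~Conley, \emph{Isolated Invariant Sets and the Morse Index}, CBMS Regional Conference Series in Mathematics, vol.~38, American Mathematical Society, 1978.

\bibitem{deturck} D.M.~DeTurck, \emph{Existence of metrics with prescribed Ricci curvature: local theory}, Invent. Math. \textbf{65} (1981), 179--207.

\bibitem{dolan} S.R.~Dolan, \emph{Instability of the Proca field on Kerr spacetime}, Phys. Rev. D \textbf{98} (2018), 104006.

\bibitem{EPr} W.E.~East and F.~Pretorius, \emph{Superradiant instability and backreaction of massive vector fields around Kerr black holes}, Phys. Rev. Lett. \textbf{119} (2017), 041101.

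\bibitem{FS} F.~Finster and J.~Smoller, \emph{Linear stability of the non-extreme Kerr black hole}, Adv. Theor. Math. Phys. \textbf{21} (2017), 1991--2085.

\bibitem{FPR} P.M.~Fitzpatrick, J.~Pejsachowicz, and L.~Recht, \emph{Spectral flow and bifurcation of critical points of strongly-indefinite functionals. Part I. General theory}, J. Funct. Anal. \textbf{162} (1999), 52--95.

\bibitem{FKKS} V.P.~Frolov, P.~Krtou\v{s}, D.~Kubiz\v{n}\'ak, and J.E.~Santos, \emph{Massive vector fields in rotating black-hole spacetimes: separability and quasinormal modes}, Phys. Rev. Lett. \textbf{120} (2018), 231103.

\bibitem{GH} G.W.~Gibbons and S.W.~Hawking, \emph{Action integrals and partition functions in quantum gravity}, Phys. Rev. D \textbf{15} (1977), 2752--2756.

\bibitem{HR} C.A.R.~Herdeiro and E.~Radu, \emph{Kerr black holes with scalar hair}, Phys. Rev. Lett. \textbf{112} (2014), 221101.

\bibitem{HRR} C.A.R.~Herdeiro, E.~Radu, and H.~R\'unarsson, \emph{Kerr black holes with Proca hair}, Class. Quantum Grav. \textbf{33} (2016), 154001.

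\bibitem{hintz} P.~Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253 (2026).

\bibitem{hod} S.~Hod, \emph{Stationary scalar clouds around rotating black holes}, Phys. Rev. D \textbf{86} (2012), 104026.

\bibitem{jabiri} F.E.~Jabiri, \emph{Stationary axisymmetric Einstein--Vlasov bifurcations of the Kerr spacetime}, arXiv:2202.10245 (2022).

\bibitem{kato} T.~Kato, \emph{Perturbation Theory for Linear Operators}, Classics in Mathematics, Springer, 1995.

\bibitem{loj} S.~{\L}ojasiewicz, \emph{Ensembles semi-analytiques}, lecture notes, IH\'ES, 1965.

\bibitem{morrey} C.B.~Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem{SBCHR} N.M.~Santos, C.L.~Benone, L.C.B.~Crispino, C.A.R.~Herdeiro, and E.~Radu, \emph{Black holes with synchronised Proca hair: linear clouds and fundamental non-linear solutions}, J. High Energy Phys. \textbf{07} (2020), 010.

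\bibitem{SR} Y.~Shlapentokh-Rothman, \emph{Exponentially growing finite energy solutions for the Klein--Gordon equation on sub-extremal Kerr spacetimes}, Commun. Math. Phys. \textbf{329} (2014), 859--891.

\bibitem{szeftel} J.~Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068 (2026).

\bibitem{whiting} B.F.~Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. \textbf{30} (1989), 1301--1305.

\end{thebibliography}
\end{document}
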